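\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\begin{document}

\title[On the remainder in Weyl's law for the modular surface]{On extreme values of the remainder in Weyl's law for the modular surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Sarnak, refining a result of Selberg, showed that the remainder $S(t)$ in Weyl's law for the modular surface is infinitely often as large as $t^{1/2}(\log t)^{-1+o(1)}$. We prove that $S(t)=\Omega_\pm\big(\sqrt{t\log\log t/\log t}\,\big)$, and that values of this size and of either sign occur in every large dyadic interval. The main tool is a form of the resonance method which requires neither multiplicativity nor positivity of the coefficients. It also produces large values of every Dirichlet polynomial of suitable length with unimodular coefficients.
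\end{abstract}

\maketitle

\section{Introduction}

Let $\frac14+t_j^2$, with $0<t_1\le t_2\le\cdots$, be the Laplace eigenvalues of the Maass cusp forms on $\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H$, and let $\mathcal N(t)$ be the number of $t_j\le t$. The remainder $S(t)$ in Weyl's law is defined by
\begin{equation}\label{weyl}
\mathcal N(t)=\frac{t^2}{12}-\frac{2t}{\pi}\log\frac{t}{e\sqrt{\pi/2}}-\frac{131}{144}+S(t);
\end{equation}
see \cite{BP}. The classical upper bound is $S(t)=O(t/\log t)$. In the other direction, Selberg observed that the high multiplicities in the length spectrum of an arithmetic surface force the remainder to be $\Omega(t^{1/2}/\log t)$; see \cite[Chapter 2]{He} and \cite{LuS}. The best lower bound for the modular surface that we know of dates from 2004, when Li and Sarnak \cite{LS} (see also \cite{Th}) related $S(t)$ to Kloosterman sums and proved that
\begin{equation}\label{lisarnak}
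S(t)=\Omega\bigg(\frac{t^{1/2}}{\log t}\exp\Big(\tfrac12(\log\log t)^{5/17}\Big)\bigg).
\end{equation}
Later computations of Then \cite{Th} indicate that \eqref{lisarnak} is not sharp, and they led him to conjecture that $S(t)=o(t^{1/2})$. This leaves open whether Selberg's bound can be improved by a power of $\log t$.

We show that it can, for both signs and in every dyadic interval.

\begin{theorem}\label{th1}
There is an absolute constant $c_0>0$ such that, for all sufficiently large $T$,
\[
\sup_{T\le t\le 2T}S(t)\ge c_0\sqrt{\frac{T\log\log T}{\log T}}
\qquad\text{and}\qquad
\inf_{T\le t\le 2T}S(t)\le -c_0\sqrt{\frac{T\log\log T}{\log T}}.
\]
\end{theorem}

The theorem is unconditional, and it improves \eqref{lisarnak} by a factor $(\log t)^{1/2-o(1)}$. It does not decide Then's conjecture. To explain its shape, write $e(x)=e^{2\pi ix}$ and
\[
\Kl(a;c)=\frac1{\sqrt c}\sum_{\substack{y \bmod c\\ (y,c)=1}}e\Big(\frac{a(y+\bar y)}{c}\Big).
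\]
Lemma \ref{mvt} below suggests that $S(t)$ is a superposition of waves indexed by the positive rationals $c/a$, with amplitudes of order $\sqrt t\,|\Kl(a;c)|/(a\sqrt c\,\log(tc/a))$. Moments of $|\Kl(1;c)|$ over $c\le x$ were studied by Fouvry and Michel \cite{FM}, and estimates of the correct order were recently obtained by Xi \cite{X} and by Jiang and Lau \cite{JL}. In particular, the second moment has order $x$ \cite{JL}. Summing the squares of the amplitudes, one therefore expects that an argument based on the mean square of $S(t)$ can reach $\sqrt{t/\log t}$ but no further. Theorem \ref{th1} exceeds this by an unbounded factor.

We obtain this factor from the resonance method of Soundararajan \cite{Sound} and Hilberdink \cite{Hi}. Like Bui, Lester, and Milinovich \cite{BLM}, who treated the zero-counting function of $\zeta(s)$, we apply the method to the signed remainder itself. The usual resonators are Euler products. They are not suited to our problem, because $\Kl(1;c)$ is neither multiplicative in $c$ nor of constant sign. Our substitute is a lower bound for the norm of a multiplicative Toeplitz matrix which depends only on the absolute values of its entries.

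Fractions $x=c/a>0$ will always be in lowest terms. We call $H(x)=ac$ the height of $x$, so that $H(xy)\le H(x)H(y)$. For $\beta:\mathbb Q_{>0}\to\mathbb C$, let $\|\beta\|_N$ denote the $\ell^2$ operator norm of the matrix $(\beta(y/x))_{H(x),H(y)\le N}$. Given a large number $N$, we put
\begin{equation}\label{param}
L=\log N,\qquad \ell=L^{1/100},\qquad \mathcal P=\{p\text{ prime}: L^{12}<p\le L^{24}\},
\end{equation}
and we let $\mathcal C$ be the set of square-free integers $c\le e^{\ell/2}$ with exactly one prime factor in $\mathcal P$. Note that $\sum_{p\in\mathcal P}1/p\asymp1$.

\begin{theorem}\label{th2}
Let $N$ be sufficiently large. Suppose that $\beta:\mathbb Q_{>0}\to\mathbb C$ satisfies
\begin{equation}\label{hyp}
|\beta(c/a)|\le\frac{d(c)}{a\sqrt c}\quad\text{for all } c/a,
\qquad\text{and}\qquad J:=\sum_{c\in\mathcal C}\frac{|\beta(c)|^2}{\log c}\ge1,
\end{equation}
where $d$ is the divisor function. Then $\|\beta\|_N\gg\sqrt{J\log N}$, with an absolute implied constant.
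\end{theorem}

In our application $J\gg\log\log N$, with a contribution from each of many dyadic ranges of $\log c$. A gain from distributing a resonator over many scales also occurs in the work of Bondarenko and Seip \cite{BS} on $\zeta(s)$, where multiplicativity and positivity are both available.

Section 5 contains a second application of Theorem \ref{th2}, to Dirichlet polynomials with arbitrary unimodular coefficients.

\section{Various lemmas}

Throughout, $\varepsilon>0$ is arbitrarily small and $A>0$ is arbitrarily large, and implied constants may depend on them. The sums $\Kl(a;c)$ are real. For $(a,c)=1$ they satisfy Weil's bound $|\Kl(a;c)|\le d(c)$ (see \cite[Corollary 11.12]{IK}), and
\begin{equation}\label{twist}
\Kl(a;c_1c_2)=\Kl(a\bar c_2;c_1)\Kl(a\bar c_1;c_2)\qquad\text{if }(c_1,c_2)=1.
\end{equation}

We begin with the length spectrum. For $n\ge3$ let $\rho_q(n)$ be the number of solutions of $y^2-ny+1\equiv0\pmod q$, and set
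\[
\mathcal L(s,n)=\frac{\zeta(2s)}{\zeta(s)}\sum_{q=1}^\infty\frac{\rho_q(n)}{q^s}=\sum_{q=1}^\infty\frac{\lambda_q(n)}{q^s}.
\]
If $n^2-4=\Delta f^2$ with $\Delta$ a fundamental discriminant, then by \cite[Proposition 3]{Z}
\begin{equation}\label{zagier}
\mathcal L(s,n)=L(s,\chi_\Delta)\sum_{k\mid f}\mu(k)\chi_\Delta(k)k^{-s}\sigma_{1-2s}(f/k).
\end{equation}
We write $\alpha(n)=\mathcal L(1,n)$, so that $\alpha(n)\ll n^\varepsilon$, and $u_n=2\log\frac{n+\sqrt{n^2-4}}2$. Let $g$ be even, smooth and compactly supported, and let $h(r)=\int_{\mathbb R} g(u)e^{iru}\,du$. The Selberg trace formula (see \cite[Proposition 2.1]{BP}) states that
\begin{equation}\label{trace}
h(\tfrac i2)+\sum_{j\ge1}h(t_j)=\int_0^\infty h(r)m(r)\,dr+2\sum_{n\ge3}\alpha(n)g(u_n)+2\sum_{n\ge2}\frac{\Lambda(n)}ng(2\log n),
\end{equation}
where
\[
m(r)=\frac{r\tanh\pi r}{6}+\frac{\frac14+\frac{2}{3\sqrt3}\cosh\frac{\pi r}3}{\cosh\pi r}+\frac1\pi\Big(\log2\pi-2\Re\frac{\Gamma'}{\Gamma}(1+2ir)\Big).
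\]
By Stirling's formula and \eqref{weyl},
\begin{equation}\label{smooth}
\int_0^tm(r)\,dr=\mathcal N(t)-S(t)+O(1)\qquad(t\ge1).
\end{equation}

The Fourier coefficients of $\alpha(n)$ were determined in \cite{BLS} and \cite{P}. We need them with a uniform error term, and for this we argue along the lines of Soundararajan and Young \cite{SY}. Put $\varrho(c)=\prod_{p\mid c}(1-p^{-2})^{-1}$.

\begin{lemma}\label{mult}
Uniformly for $(a,c)=1$ and $Y\ge3$ we have
\[
\sum_{3\le n\le Y}\alpha(n)e\Big(-\frac{an}c\Big)=\frac{\varrho(c)\Kl(a;c)}{c^{3/2}}\,Y+O\big(c\,Y^{3/4+\varepsilon}\big).
\]
\end{lemma}

\begin{proof}
Let $Q=Y^{3/2}$. Moving the line of integration to $\Re s=-1/2$, and using \eqref{zagier} and the convexity bound, we find that
\begin{equation}\label{alphaQ}
\alpha_Q(n):=\sum_{q=1}^\infty\frac{\lambda_q(n)}qe^{-q/Q}=\frac1{2\pi i}\int_{(2)}\mathcal L(1+s,n)Q^s\Gamma(s)\,ds=\alpha(n)+O\Big(\frac{n^{1/2+\varepsilon}}{Q^{1/2}}\Big).
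\end{equation}
Now $\rho_q(n)$ counts the units $y$ with $y+\bar y\equiv n\pmod q$. Hence the mean value over $n$ of $\rho_q(n)e(-an/c)$ vanishes unless $c\mid q$, and in that case it equals $\sqrt c\Kl(a;c)\varphi(q)/(q\varphi(c))$. Since
\[
\frac{\zeta(2s)}{\zeta(s)}\sum_{q\equiv0\ (c)}\frac{\varphi(q)}{\varphi(c)q^{1+s}}=\frac{\zeta(2s)}{c^{1+s}}\prod_{p\nmid c}\Big(1-\frac1{p^{1+s}}\Big),
\]
a comparison of coefficients gives $\alpha_Q(n)=\sum_{\xi\in\mathbb Q/\mathbb Z}b(\xi)e(n\xi)$, where
\[
b\Big(\frac ac\Big)=\frac{\Kl(a;c)}{c^{3/2}}\sum_{k\ge1}\ \sum_{(l,c)=1}\frac{\mu(l)}{k^2l^2}\,e^{-ck^2l/Q}.
\]
Thus $b(a/c)\ll d(c)c^{-3/2}e^{-c/Q}$. Moreover, the inequality $1-e^{-u}\le\min(1,u)$ shows that $b(a/c)=\varrho(c)\Kl(a;c)c^{-3/2}+O(Q^{-1/2})$.

We multiply the expansion of $\alpha_Q(n)$ by $e(-an/c)$ and sum over $n$. The frequency $\xi=a/c$ gives the main term, with an error $O(Y^{1/4})$. The frequencies $\xi\ne a/c$ with a given denominator $c'$ satisfy $\sum\|\xi-a/c\|^{-1}\ll cc'\log 2c'$, where $\|\cdot\|$ is the distance to the nearest integer. So all the other frequencies together contribute $O(cQ^{1/2+\varepsilon})$. Finally, the error in \eqref{alphaQ} contributes $O(Y^{3/4+\varepsilon})$.
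\end{proof}

Fix a smooth function $\Phi\ge0$ supported in $[1,2]$ with $\int\Phi=1$, and put
\[
\vartheta(t)=2t\log\frac{t}{\pi e}.
\]
The next lemma supplies the mean values needed for the resonance method.

\begin{lemma}\label{mvt}
Let $T$ be large, and let $x=c/a$ have height $H\le T^{1/10}$. Then
\begin{equation}\label{mv0}
\int S(t)\,x^{2it}\,\Phi\Big(\frac tT\Big)\,dt\ll H^2T^{4/3}
\end{equation}
and
\begin{equation}\label{mv1}
\int S(t)\,e^{i\vartheta(t)}x^{2it}\,\Phi\Big(\frac tT\Big)\,dt=e^{3\pi i/4}\frac{T^{3/2}}{\log T}\,\beta_T(x)+O\big(H^2T^{4/3}\big),
\end{equation}
where
\begin{equation}\label{betaT}
\beta_T(x)=\frac{\Kl(a;c)}{a\sqrt c}\cdot\frac{\varrho(c)}{2\pi^{3/2}}\int_1^2\frac{\sqrt v\,\Phi(v)\log T}{\log(vTx/\pi)}\,dv.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta(t)$ be $2t\log x$ or $\vartheta(t)+2t\log x$, and let $f(t)=e^{i\theta(t)}\Phi(t/T)$. In both cases $|\theta'(t)|\le3\log T$ on $[T,2T]$. The function $h(r)=\int_{|r|}^\infty f(t)\,dt$ is even, smooth and compactly supported, and
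\[
g(u):=\frac1{2\pi}\int_{\mathbb R} h(r)e^{-iru}\,dr=\frac1{\pi u}\int f(t)\sin(tu)\,dt\ll\frac T{|u|}.
\]
For $|u|\ge4\log T$, repeated integration by parts shows that $g$ and each of its derivatives are $O((T|u|)^{-A})$. Let $W$ be a fixed even smooth function, equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. We apply \eqref{trace} to $g_1(u)=g(u)W(u/\log T)$. Its transform $h_1$ satisfies $h_1(r)-h(r)\ll T^{-A}(1+|r|)^{-A}$ for real $r$. Also
\[
h_1(\tfrac i2)=\frac2\pi\int f(t)\int_0^\infty\frac{\sin tu}u\,W\Big(\frac u{\log T}\Big)\cosh\frac u2\,du\,dt\ll T.
\]
Indeed, the Fourier transform of $W(u/\log T)\cosh(u/2)$ at $r$ is $O(T^3|r|^{-A})$, so the inner integral is $\pi/2+o(1)$ by Fourier inversion. The sum involving $\Lambda(n)$ is $O(T\log T)$. Since $\sum_jh(t_j)=\int f(t)\mathcal N(t)\,dt$ and $\int_0^\infty h(r)m(r)\,dr=\int f(t)\int_0^tm(r)\,dr\,dt$, we deduce from \eqref{smooth} that
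\begin{equation}\label{Sf}
\int S(t)f(t)\,dt=2\sum_{n\ge3}\alpha(n)g_1(u_n)+O(T\log T).
\end{equation}
This sum has $O(T^{5/2})$ non-zero terms.

Suppose first that $\theta(t)=2t\log x$. Then $g(u)\ll T^{-A}$ for $u\ge2|\log x|+1$, so only the terms with $n\le3H$ matter in \eqref{Sf}. They contribute $O(TH^{1+\varepsilon})$, which proves \eqref{mv0}.

Suppose now that $\theta(t)=\vartheta(t)+2t\log x$. For $u\ge1$ put $\tau=\pi e^{u/2}/x$. The phase $\theta(t)+tu$ has derivative at least $\log T$, and therefore
\[
g(u)=\frac i{2\pi u}\int\Phi\Big(\frac tT\Big)\exp\Big(2it\log\frac t{e\tau}\Big)\,dt+O(T^{-A}).
\]
The integral is $O(T^{-A})$ unless $T/2\le\tau\le4T$. In that range, stationary phase evaluates it as $e^{\pi i/4}\sqrt{\pi\tau}\,\Phi(\tau/T)e^{-2i\tau}+O(T^{-1/2})$. If $u=u_n$ lies in this range, then $n\asymp Tx$, $g_1(u_n)=g(u_n)$, and $\tau=\tau_n+O(H^2/T)$ with $\tau_n=\pi n/x$. Hence
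\[
g_1(u_n)=\frac{e^{3\pi i/4}}{4\sqrt\pi}\cdot\frac{\sqrt{\tau_n}\,\Phi(\tau_n/T)}{\log n}\,e\Big(-\frac{an}c\Big)+O\big(H^2T^{-1/2}\big).
\]
The error terms contribute $O(H^3T^{1/2+\varepsilon})=O(T)$ to \eqref{Sf}. The weight multiplying $e(-an/c)$ is supported in $n\le TH$ and has total variation $O(\sqrt T)$. By Lemma \ref{mult} and partial summation, the right-hand side of \eqref{Sf} is thus
\[
\frac{e^{3\pi i/4}}{2\sqrt\pi}\cdot\frac{\varrho(c)\Kl(a;c)}{c^{3/2}}\cdot\frac x\pi\int\frac{\sqrt\tau\,\Phi(\tau/T)}{\log(\tau x/\pi)}\,d\tau+O\big(\sqrt T\,H\,(TH)^{3/4+\varepsilon}\big),
\]
and \eqref{mv1} follows.
\end{proof}

We also require a lower bound for the second moment of Kloosterman sums over the moduli in $\mathcal C$. Because of this restriction on the moduli we include a proof. The device of using three large prime factors is due to Michel \cite{M}; factorizations of this kind are also used in \cite{FM} and \cite{X}.

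\begin{lemma}\label{kloost}
For large $N$ we have
\[
\sum_{c\in\mathcal C}\frac{\Kl(1;c)^2}{c\log c}\gg\log\log N
\qquad\text{and}\qquad
\sum_{c\in\mathcal C}\frac{1}{c\log c}\gg\log\log N.
\]
\end{lemma}

\begin{proof}
Katz \cite[Example 13.6]{K} proved that the $p-1$ numbers $p^{-1/2}\sum_{y\in\mathbb F_p^\times}e((y+b\bar y)/p)$, $b\in\mathbb F_p^\times$, become equidistributed for the semicircle law as $p\to\infty$. The number corresponding to $b=a^2$ is $\Kl(a;p)$, and squaring is at most two-to-one. So there is an absolute $\eta>0$ such that, for large $p$, we have $|\Kl(a;p)|<\eta$ for at most one sixth of the $a\in\mathbb F_p^\times$.

Let $\ell^{1/2}\le\log Z\le\ell/8$. Let $I_1,I_2,I_3$ be the sets of primes in $(Z,Z^{1.1}]$, $(Z^{1.1},Z^{1.2}]$, $(Z^{1.2},Z^{1.3}]$, and let $\mathcal M$ be the set of square-free $m\le Z^{1/5}$ with exactly one prime factor in $\mathcal P$. The integers
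\begin{equation}\label{moduli}
c=mp_1p_2p_3\qquad(m\in\mathcal M,\ p_i\in I_i)
\end{equation}
are distinct and lie in $\mathcal C\cap(Z^3,Z^4]$. We shall show that the sums of $\Kl(1;c)^2/c$ and of $1/c$ over these integers are both $\gg\log Z$. This suffices, because $\log Z$ can be taken to be any of $\gg\log\log N$ powers of $2$, and the corresponding intervals $(Z^3,Z^4]$ are disjoint.

Let $w(m)$ be the mean of $\Kl(a;m)^2$ over the reduced residues $a$. By \eqref{twist}, $w$ is multiplicative. For odd $p$ the congruence $y+\bar y\equiv y'+\bar y'\pmod p$ has $2p-4$ solutions, whence $w(p)=(p^2-2p-1)/(p^2-p)$; also $w(2)=1/2$. Give the weight $w(m')/m'$ to each square-free $m'$ composed of primes $p\le Z^{1/20}$ outside $\mathcal P$. The total weight is $\asymp\log Z$, and the weighted mean of $\log m'$ is at most $\frac1{20}\log Z+O(1)$. So at least half of the weight lies on $m'\le Z^{1/6}$. Taking $m=pm'$ with $p\in\mathcal P$, we obtain
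\begin{equation}\label{msum}
\sum_{m\in\mathcal M}\frac1m\ \ge\ \sum_{m\in\mathcal M}\frac{w(m)}m\gg\log Z.
\end{equation}
As $B_i:=\sum_{p\in I_i}1/p\asymp1$, this deals with the sum of $1/c$.

For a Dirichlet character $\chi$ put $B_i(\chi)=\sum_{p\in I_i}\chi(p)/p$. Let $q=mp_3$, so that $q\le Z^{3/2}$, and let $G$ be a function on $(\mathbb Z/q\mathbb Z)^\times$ with mean $\langle G\rangle$ and $|G|\le d(q)^2$. Expanding $G$ in characters and using the Cauchy--Schwarz inequality, we have
\begin{equation}\label{equi}
\sum_{p_1\in I_1,\,p_2\in I_2}\frac{G(p_1p_2)}{p_1p_2}=B_1B_2\langle G\rangle+O\big(d(q)^2E(q)^{1/2}\big),
\end{equation}
where $E(q)$ is the sum of $|B_1(\chi)B_2(\chi)|^2$ over the non-principal characters modulo $q$. No prime of $I_1\cup I_2$ divides $q$, so we may pass to primitive characters to get
\[
\sum_{q=mp_3}\frac{E(q)}q\ll\log Z\sum_{1<f\le Z^{3/2}}\frac1f\sum_{\substack{\chi\bmod f\\ \text{primitive}}}|B_1(\chi)B_2(\chi)|^2.
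\]
By the Siegel--Walfisz theorem, the terms with $f\le(\log Z)^{23}$ contribute $O((\log Z)^{-A})$. For larger $f$ we split the range $Z^2<p_1p_2\le Z^3$ dyadically and apply the multiplicative large sieve \cite[Theorem 7.13]{IK}. This shows that the part $F<f\le2F$ of the sum over $f$ is $\ll(\log Z)^2(F/Z^2+1/F)$. It follows that $\sum_qE(q)/q\ll(\log Z)^{-20}$, and so
\begin{equation}\label{errors}
\sum_{q=mp_3}\frac{d(q)^2E(q)^{1/2}}q\ll(\log Z)^{-10}\bigg(\sum_{q\le Z^{3/2}}\frac{d(q)^4}q\bigg)^{1/2}\ll1.
\end{equation}

Attach to each integer \eqref{moduli} the weight $\Kl(\overline{p_1p_2p_3};m)^2/c$, and call it $i$-bad if $|\Kl(\overline{c/p_i};p_i)|<\eta$. Let $\Sigma=B_1B_2B_3\sum_{m\in\mathcal M}w(m)/m$. Applying \eqref{equi} and \eqref{errors} with $G(n)=\Kl(\overline{np_3};m)^2$, we see that the total weight is $\Sigma+O(1)$. If this $G$ is multiplied by the indicator of the condition $|\Kl(\overline{nm};p_3)|<\eta$, then $\langle G\rangle\le w(m)/6$ by the Chinese remainder theorem. Hence the $3$-bad integers have weight at most $\Sigma/6+O(1)$. The same argument applies with the three sets $I_i$ permuted. By \eqref{twist} and \eqref{msum}, the sum of $\Kl(1;c)^2/c$ over the integers which are not $i$-bad for any $i$ is at least $\eta^6(\Sigma/2+O(1))\gg\log Z$.
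\end{proof}

Our last lemma concerns functions on the torus of points $z=(z_q)$, where $|z_q|=1$ and $q$ runs over a finite set of primes. For a positive rational $x=\prod q^{\nu_q(x)}$ composed of these primes we write $z^x=\prod z_q^{\nu_q(x)}$. Norms are taken with respect to Haar probability measure. Let $\partial_q$ denote differentiation with respect to $\arg z_q$, and put
\[
|\nabla f|^2=\sum_q(\log q)\,|\partial_qf|^2.
\]
For a smooth function $f=\sum_x\widehat f(x)z^x$ we have $\|\nabla f\|_2^2=\sum_x|\widehat f(x)|^2\sum_q\nu_q(x)^2\log q$. Since $\log H(x)=\sum_q|\nu_q(x)|\log q$, it follows that
\begin{equation}\label{energy}
\sum_x|\widehat f(x)|^2\log H(x)\ \le\ \|\nabla f\|_2^2\ \le\ 2\sum_x|\widehat f(x)|^2(\log H(x))^2.
\end{equation}

\begin{lemma}\label{torus}
Let $\ell\ge4$, and let $f_1,f_2$ be trigonometric polynomials with $|\widehat f_i(c/a)|\le d(c)c^{-1/2-1/\ell}a^{-3/4}$. Then $\|f_1\|_4\ll\ell^4$ and $\|\nabla(f_1\overline{f_2})\|_2\ll\ell^9$.
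\end{lemma}

\begin{proof}
The function
\[
M(z)=\prod_q\big(1-q^{-1/2-1/(2\ell)}z_q\big)^{-2}\big(1-q^{-5/8}\,\overline{z_q}\big)^{-1}
\]
has non-negative Fourier coefficients, and $|\widehat f_i(x)|\le H(x)^{-1/(2\ell)}\widehat M(x)$. By submultiplicativity of the height, the coefficient of $z^x$ in $f_i\overline{f_j}$ is therefore at most $H(x)^{-1/(2\ell)}$ times the corresponding coefficient of $|M|^2$ in absolute value. Now
\[
\|M\|_4^4=\prod_q\big(1+16q^{-1-1/\ell}+O(q^{-9/8})\big)\ll\ell^{16}.
\]
Both assertions follow from Parseval's identity, \eqref{energy}, and the bound $(\log H)^2\ll\ell^2H^{1/\ell}$.
\end{proof}

\section{Proof of Theorem \ref{th1}}

Here we deduce Theorem \ref{th1} from Theorem \ref{th2}, whose proof is given in Section 4.

\begin{proof}[Proof of Theorem \ref{th1}]
Take $N=T^{1/50}$. Define $\beta(x)=\beta_T(x)$ by \eqref{betaT} when $H(x)\le T^{1/10}$, and put $\beta(x)=0$ otherwise. For large $T$, the factor multiplying $\Kl(a;c)/(a\sqrt c)$ in \eqref{betaT} lies between a positive absolute constant and $1$. By Weil's bound and Lemma \ref{kloost}, the hypotheses \eqref{hyp} hold with $J\gg\log\log T$. Theorem \ref{th2} thus provides sequences $r(x)$ and $s(y)$ of $\ell^2$ norm one, supported on the rationals of height at most $N$, such that
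\begin{equation}\label{vectors}
\sum_{x,y}\beta(y/x)\overline{r(x)}s(y)=\|\beta\|_N\gg\sqrt{\log T\log\log T}.
\end{equation}
There are at most $N^2$ such rationals, so the $\ell^1$ norms of $r$ and $s$ are at most $N$.

We use the two resonators
\[
R_\pm(t)=\sum_xr(x)x^{2it}\pm e^{i\vartheta(t)-3\pi i/4}\sum_ys(y)y^{2it},
\]
for which
\begin{align*}
|R_\pm(t)|^2&=\sum_{x,y}\Big(\overline{r(x)}r(y)+\overline{s(x)}s(y)\Big)\Big(\frac yx\Big)^{2it}\\
&\qquad\pm2\Re\bigg\{e^{i\vartheta(t)-3\pi i/4}\sum_{x,y}\overline{r(x)}s(y)\Big(\frac yx\Big)^{2it}\bigg\}.
\end{align*}
In these sums $H(y/x)\le N^2$. Hence $|\log(y/x)|\ge N^{-2}$ if $x\ne y$, and $\vartheta'(t)+2\log(y/x)\ge\log T$ for $t\in[T,2T]$. Integration by parts gives
\begin{equation}\label{den}
\int|R_\pm(t)|^2\,\Phi\Big(\frac tT\Big)\,dt=2T+O(1).
\end{equation}
On the other hand, by Lemma \ref{mvt} and \eqref{vectors},
\begin{equation}\label{num}
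\pm\int S(t)\,|R_\pm(t)|^2\,\Phi\Big(\frac tT\Big)\,dt=\frac{2T^{3/2}}{\log T}\,\|\beta\|_N+O\big(N^6T^{4/3}\big),
\end{equation}
and $N^6T^{4/3}<T^{1.46}$. The weight $|R_\pm(t)|^2\Phi(t/T)$ is non-negative and supported in $[T,2T]$. Dividing \eqref{num} by \eqref{den}, we conclude that
\[
\sup_{T\le t\le2T}\pm S(t)\ \ge\ (1+o(1))\frac{\sqrt T}{\log T}\,\|\beta\|_N\ \gg\ \sqrt{\frac{T\log\log T}{\log T}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th2}}

We view the matrix as a compression of multiplication by a function $D$ on a torus, and we construct the resonator as the square root of a density on that torus. The variables indexed by $\mathcal P$ are given a slight bias, in a direction which depends on all the other variables and is chosen to increase $\Re D$. The length of the resonator is then controlled through the first inequality in \eqref{energy}.

\begin{proof}[Proof of Theorem \ref{th2}]
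We keep the notation \eqref{param} and divide the argument into five steps.

\smallskip
\emph{Step 1: simplifying the coefficients.} Multiplying $\beta$ by a unitary character of $\mathbb Q_{>0}$ conjugates the matrix by a diagonal unitary matrix, and so does not change $\|\beta\|_N$. Let $\nu(x)=\sum_{p\in\mathcal P}\nu_p(x)$. The indicator of the condition $\nu(x)=1$ equals $\int_0^1e(-\theta)e(\theta\nu(x))\,d\theta$. The function $\max(0,1-|\log x|/\ell)$ is the average of the characters $x^{iu}$ against a Fej\'er kernel. Consequently, if we set
\[
\gamma(x)=\beta(x)\max\Big(0,1-\frac{|\log x|}\ell\Big)\qquad\text{when }\nu(x)=1\text{ and }H(x)\le N^2,
\]
and $\gamma(x)=0$ otherwise, then $\|\gamma\|_N\le\|\beta\|_N$. (Values at heights above $N^2$ do not occur in the matrix.) If $\gamma(c/a)\ne0$ then $c\le ae^\ell$, so
\begin{equation}\label{gamma}
\gamma(c/a)\ll d(c)\,c^{-1/2-1/\ell}a^{-3/4}.
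\end{equation}
Moreover,
\[
J_0:=\sum_{c\in\mathcal C}\frac{|\gamma(c)|^2}{\log c}\ \ge\ \frac J4\ \ge\ \frac14.
\]

Let $D(z)=\sum_x\gamma(x)z^x$, on the torus indexed by the primes up to $N^2$. We claim that if all frequencies of a trigonometric polynomial $\psi_0$ have height at most $N^{1/10}$, then
\begin{equation}\label{compress}
\|D\psi_0\|_2\le\big(\|\beta\|_N+1\big)\|\psi_0\|_2.
\end{equation}
The part of $D\psi_0$ with frequencies of height at most $N$ has norm at most $\|\gamma\|_N\|\psi_0\|_2$. The rest has norm at most $\|D^*\|_2\|\psi_0\|_\infty$, where $D^*$ consists of the terms of $D$ with $ac>N^{9/10}$. These terms have $a>N^{2/5}$, because $c\le ae^\ell$, and so $\|D^*\|_2^2\ll\ell^4N^{-1/5}$ by \eqref{gamma}. Since $\|\psi_0\|_\infty^2\ll N^{1/10}L\|\psi_0\|_2^2$ by the Cauchy--Schwarz inequality, the claim follows.

\smallskip
\emph{Step 2: localizing the variables outside $\mathcal P$.} Write $z=(u,v)$, where $u=(u_p)_{p\in\mathcal P}$ and $v$ comprises the remaining variables, and let $\E$ denote integration over $v$. We expand
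\[
D(u,v)=\sum_xA_x(v)\,u^x,
\]
where $x$ runs over the rationals composed of primes in $\mathcal P$ with $\nu(x)=1$. For $p\in\mathcal P$ let
\[
F_p(v)=\sum_{m:\ pm\in\mathcal C}\frac{\gamma(pm)}{\log pm}\,v^m,
\]
and define
\[
G(v)=\Re\sum_{p\in\mathcal P}A_p\overline{F_p},\qquad K(v)=\sum_{p\in\mathcal P}\big(|F_p|^2\log p+|\nabla F_p|^2\big).
\]
Since the elements of $\mathcal C$ are square-free, Parseval's identity gives
\begin{equation}\label{means}
\E\,G=\E\,K=J_0.
\end{equation}
By \eqref{gamma} and Lemma \ref{torus},
\begin{equation}\label{norms}
\|A_{c/a}\|_4\ll\frac{\ell^4d(c)}{c^{1/2}a^{3/4}},\qquad\|F_p\|_4\ll\frac{\ell^4}{\sqrt p},\qquad\|G\|_2\ll\ell^8,\qquad\|\nabla G\|_2\ll\ell^9.
\end{equation}

The mean of $G$ may be carried by a small set, so we pass to a suitable level set. Fix a smooth real function $\phi$ supported in $[1,2]$ with $\int\phi(y)^2\,dy/y=1$. Put $\omega_\lambda(v)=\phi(G(v)/\lambda)$ and
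\[
\lambda_0=J_0/8,\qquad\lambda_1=4\|G\|_2^2/J_0,
\]
so that $1/32\le\lambda_0<\lambda_1\ll\ell^{16}$. The function $\int_{\lambda_0}^\infty\omega_\lambda^2\,d\lambda/\lambda$ takes values in $[0,1]$, vanishes where $G\le\lambda_0$, and equals $1$ where $G\ge2\lambda_0$. Its product with $G$ is therefore at least $G-2\lambda_0$, and \eqref{means} yields
\[
\int_{\lambda_0}^\infty\E\Big[\omega_\lambda^2\Big(G-\frac K4-\frac{G^2}{\lambda_1}\Big)\Big]\frac{d\lambda}\lambda\ \ge\ J_0-\frac{J_0}4-\frac{J_0}4-\frac{J_0}4\ \ge\ \frac1{16}.
\]
The integrand is non-positive for $\lambda\ge\lambda_1$. Hence there is a $\lambda\in[\lambda_0,\lambda_1]$ for which $\omega=\omega_\lambda$ satisfies $\E[\omega^2(G-K/4)]\gg1/\log\ell$. We fix this $\lambda$. As $\lambda\le G\le2\lambda$ on the support of $\omega$, we obtain
\begin{equation}\label{omega}
\E[\omega^2K]\le8\lambda\|\omega\|_2^2,\qquad\|\omega\|_2^2\gg\ell^{-17},\qquad\|\nabla\omega\|_2^2\ll\ell^{18},
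\end{equation}
where the last bound comes from \eqref{norms}.

\smallskip
\emph{Step 3: the resonator.} Let $\kappa=(L/(2000\lambda))^{1/2}$, so that $\kappa\le\sqrt L$. For $p\in\mathcal P$ put
\[
w_p(v)=\frac{\kappa F_p(v)}{\big(1+p\kappa^2|F_p(v)|^2/L^2\big)^{1/2}}.
\]
For every $k\ge0$ the map $\zeta\mapsto\zeta(1+k|\zeta|^2)^{-1/2}$ is smooth and $1$-Lipschitz on $\mathbb C$. Thus
\begin{equation}\label{w}
|w_p|\le\min\Big(\frac L{\sqrt p},\,\kappa|F_p|\Big),\qquad|\partial_qw_p|\le\kappa|\partial_qF_p|,\qquad|w_p-\kappa F_p|\le p\,|F_p|^3,
\end{equation}
where the last inequality uses $\kappa^3\le L^2$. In particular $|w_p|\le1/2$. We define
\[
e_p=\big(1+\Re(w_p(v)u_p)\big)^{1/2},\qquad\psi(u,v)=\omega(v)\prod_{p\in\mathcal P}e_p.
\]
The function $\psi$ is real and smooth. For each $v$ we have $\int e_p^2\,du_p=1$, so $d\mu_v=\prod_pe_p^2\,du_p$ is a product probability measure and $\|\psi\|_2=\|\omega\|_2$.

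\smallskip
\emph{Step 4: the length of the resonator.} Let $q\notin\mathcal P$. Differentiating $\int e_p^2\,du_p=1$ gives $\int e_p\,\partial_qe_p\,du_p=0$. Hence the terms obtained by applying the product rule to $\partial_q\psi$ are mutually orthogonal as functions of $u$. Furthermore, $|\partial_qe_p|\le|\partial_qw_p|$ and $|\partial_pe_p|\le|w_p|$. It follows from \eqref{w} and \eqref{omega} that
\[
\|\nabla\psi\|_2^2\le\|\nabla\omega\|_2^2+\kappa^2\,\E[\omega^2K]\le\Big(O(\ell^{35})+\frac L{250}\Big)\|\psi\|_2^2.
\]
Let $\psi_0$ be the part of the Fourier series of $\psi$ with frequencies of height at most $N^{1/10}$. Since $\ell^{35}=o(L)$, the first inequality in \eqref{energy} shows that
\begin{equation}\label{tail}
\|\psi-\psi_0\|_2^2\le\frac{10}L\|\nabla\psi\|_2^2\le\frac1{16}\|\psi\|_2^2.
\end{equation}

\smallskip
\emph{Step 5: the size of $D$.} Write $D=D_1+D_2$, where $D_1=\sum_{p\in\mathcal P}A_pu_p$ and $D_2$ consists of the terms $A_xu^x$ with $x=c/a$ and $a>1$.

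Under $\mu_v$ the $u_p$ are independent and have means $\overline{w_p}/2$. So $D_1$ has variance at most $\sum_p|A_p|^2$, and by \eqref{w} the real part of its mean differs from $\kappa G/2$ by at most $\sum_pp|F_p|^3|A_p|$. By H\"older's inequality and \eqref{norms},
\begin{equation}\label{D1}
\E\int\Big|\Re D_1-\frac{\kappa G}2\Big|\,d\mu_v\ll\ell^4\bigg(\sum_{p\in\mathcal P}\frac1p\bigg)^{1/2}+\ell^{16}\sum_{p\in\mathcal P}\frac1p\ll\ell^{16}.
\end{equation}

For the terms of $D_2$ we have $\nu(c)=\nu(a)+1\le2\nu(a)$. Also $L^2p^{-3/4}\le1/(L\sqrt p)$ for $p\in\mathcal P$. Hence \eqref{norms} gives
\[
\|A_x\|_2\ll\ell^4\,\frac{d(c)}{c^{1/2}a^{3/4}}\,L^{2\nu(a)-\nu(c)}\le\ell^4\prod_{p\in\mathcal P}\Big(\frac2{L\sqrt p}\Big)^{|\nu_p(x)|}.
\]
By \eqref{w} we have $|\int u_p^k\,d\mu_v|\le(L/\sqrt p)^{|k|}$ for every integer $k$ and every $v$. Expanding the square, and using $L^{|k-k'|}\le L^{|k|+|k'|}$, we find that
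\begin{equation}\label{D2}
\begin{split}
\E\int|D_2|^2\,d\mu_v&\ll\ell^8\prod_{p\in\mathcal P}\ \sum_{k,k'\in\mathbb Z}\Big(\frac2{\sqrt p}\Big)^{|k|+|k'|}p^{-|k-k'|/2}\\
&=\ell^8\prod_{p\in\mathcal P}\Big(1+O\Big(\frac1p\Big)\Big)\ll\ell^8.
\end{split}
\end{equation}
Since $\omega$ is bounded, \eqref{D1}, \eqref{D2} and \eqref{omega} together imply that
\[
\int\Big|\Re D-\frac{\kappa G}2\Big|\,\psi^2\,dz\ll\ell^{16}\ll\ell^{33}\|\psi\|_2^2.
\]

Put $V=\kappa\lambda/4$. Then $V\gg\sqrt{\lambda L}\gg\sqrt{JL}$, and $\kappa G/2\ge2V$ on the support of $\psi$. By Markov's inequality, the set $\mathcal B=\{z:|D(z)|<V\}$ satisfies
\[
\int_{\mathcal B}\psi^2\,dz\ll\ell^{33}L^{-1/2}\|\psi\|_2^2,
\]
so this integral is at most $\|\psi\|_2^2/16$ when $N$ is large. Together with \eqref{tail}, this gives
\[
\|D\psi_0\|_2\ge V\Big(\|\psi\|_2-\|\psi\mathbf 1_{\mathcal B}\|_2-\|\psi-\psi_0\|_2\Big)\ge\frac V2\|\psi\|_2.
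\]
As $\|\psi_0\|_2\le\|\psi\|_2$ and $\psi\ne0$, we conclude from \eqref{compress} that $\|\beta\|_N\ge V/2-1\gg\sqrt{J\log N}$.
\end{proof}

\section{An Omega theorem for Dirichlet polynomials}

Let $P(t)=\sum_{n\le X}a_nn^{-1/2-it}$, where the $a_n$ are arbitrary complex numbers of modulus one. For $X\le T^{1/2}$, the mean square of $P(t)$ on $[T,2T]$ shows that $|P(t)|\gg\sqrt{\log X}$ somewhere in that interval. Theorem \ref{th2} gives larger values, with no further assumption on the coefficients.

\begin{theorem}\label{th3}
Let $T$ be large and let $\exp((\log T)^{1/100})\le X\le T^{1/2}$. Then, uniformly in the $a_n$,
\[
\max_{T\le t\le2T}|P(t)|\gg\sqrt{\log T\log\log T}.
\]
\end{theorem}

\begin{proof}
Take $N=T^{1/10}$. Let $\beta(n)=a_n/\sqrt n$ for integers $n\le X$, and let $\beta$ vanish at all other rationals. Since $\mathcal C\subset[1,X]$, the second estimate of Lemma \ref{kloost} shows that \eqref{hyp} holds with $J\gg\log\log T$. By Theorem \ref{th2} there are unit vectors $r$ and $s$, supported on heights at most $N$, which satisfy \eqref{vectors}. Put $R_0(t)=\sum_xr(x)x^{it}$ and $R_1(t)=\sum_ys(y)y^{it}$.

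For $n\le X$ and $H(x),H(y)\le N$, the rational $y/(xn)$ has height at most $T^{7/10}$. So its logarithm is either zero or at least $T^{-7/10}$ in absolute value, and integration by parts gives
\[
\int P(t)\overline{R_0(t)}R_1(t)\,\Phi\Big(\frac tT\Big)\,dt=T\|\beta\|_N+O(1).
\]
In the same way, $\int|R_i(t)|^2\Phi(t/T)\,dt=T+O(1)$ for $i=0,1$. An application of the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\end{document}
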